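\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{hypothesis}[thm]{Hypothesis}

\DeclareMathOperator{\Ku}{Ku}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rank}{rank}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bC}{\mathbb{C}}
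\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bV}{\mathbb{V}}

\title{Strange duality for cubic threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Strange duality is the expectation that the spaces of theta functions on two moduli spaces with orthogonal numerical classes are dual to each other. We prove it for the Bridgeland moduli spaces in the Kuznetsov component of any smooth complex cubic threefold, for every orthogonal pair of classes, primitive or not. The common dimension of the two spaces is the length of a finite Quot scheme. No Verlinde formula is used. Instead, an estimate on Harder--Narasimhan strata shows that a trace along the universal Quot scheme inverts the duality map. When both moduli spaces surject onto the intermediate Jacobian, a virtual form of this trace shows that higher cohomology vanishes. In that case we deduce a duality with fixed Abel--Jacobi invariant and a Fourier--Mukai symmetry of Verlinde complexes.
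\end{abstract}

\tableofcontents

\section{Introduction}

Let $C$ be a smooth projective curve. The strange duality theorem, proved by Belkale \cite{Bel} for general $C$ and by Marian and Oprea \cite{MO} for all $C$, exchanges the rank and the level of non-abelian theta functions on $C$. It has three standard forms:
\begin{enumerate}[label=(\Alph*)]
\item Theta functions on two moduli spaces of bundles with orthogonal numerical classes are dual, once both theta bundles are twisted by a principal polarization of the Jacobian \cite{MO};\label{I:sym}
\item Without this twist, they are dual if the determinant is fixed on one side and varies on the other; and\label{I:fixed}
\item The pushforwards of the two theta bundles to the Jacobian are exchanged, up to duality, by the Fourier--Mukai transform. This formulation is due to Popa \cite{Po}.\label{I:FM}
\end{enumerate}
There is a parallel theorem for quiver representations \cite{DSW}. For surfaces the corresponding conjecture goes back to Le Potier, and we refer to \cite{MO2,BGJ,Yu} for its formulation and for many special cases.

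On a threefold the problem is harder even to state, because moduli spaces of sheaves are usually reducible and singular. A good setting is the Kuznetsov component of a smooth cubic threefold $Y$,
\[
\Ku(Y)=\langle \cO_Y,\cO_Y(1)\rangle^{\perp}\subset D^b(Y).
\]
Its moduli spaces include the Fano surface of lines \cite{BMMS}, a resolution of the theta divisor of the intermediate Jacobian $J$ \cite{BBF}, and compactifications of the moduli of Ulrich bundles \cite{FP}. Li, Lin, Pertusi and Zhao \cite{LLPZ} showed that these spaces resemble moduli of bundles on a curve, with the Abel--Jacobi map in place of the determinant. It is natural to ask whether they satisfy strange duality. We know of no earlier general result on this question.

The method of \cite{Bel,MO,DSW}, used on surfaces in \cite{BGJ}, starts from a finite Quot scheme. Its $N$ points give $N$ independent theta functions, and one then checks, by computing both numbers, that $N$ is the dimension of the space of theta functions. Neither computation is available for $\Ku(Y)$. Our contributions are the following:
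\begin{itemize}
\item We replace the two computations by an interpolation formula, Proposition \ref{P:interpolation}, which shows directly that the $N$ theta functions span.
\item We use it to prove the analogue of \ref{I:sym} for every smooth cubic threefold and every orthogonal pair of classes, Theorem \ref{T:main}.
\item Away from the two smallest moduli spaces, we prove that higher cohomology vanishes, Theorem \ref{T:vanishing}, and obtain the analogues of \ref{I:fixed} and \ref{I:FM}, Theorem \ref{T:FM}.
\end{itemize}

The idea can be seen in the Lagrange interpolation formula for a polynomial of degree less than $N$. As a function of the $N$ nodes, the interpolating sum is the trace of a differential form, so it has no poles when nodes collide. By Liouville's theorem it is independent of the nodes, and to evaluate it at a point one may take that point to be a node. For us the set of nodes is the Quot scheme of an object $V$, and the work lies in showing that there are no poles as $V$ varies.

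\subsection{Determinant line bundles}

We use the Serre-invariant stability condition on $\Ku(Y)$, reviewed in Section \ref{S:review}. A \emph{class} means a nonzero element $x$ of the numerical Grothendieck group together with a choice of its phase $\phi(x)\in\mathbb R$. We write $|x|^2=-\chi(x,x)$, which takes the values $1,3,4,7,9,\ldots$. Let $\fM(x)$ be the stack of semistable objects of class $x$, let $M(x)$ be its good moduli space, and let $a:M(x)\to J$ be the Abel--Jacobi map. By a \emph{theta divisor} we mean any translate of the principal polarization divisor of $J$. The map $a$ is surjective exactly when $|x|\ge 2$. If $|x|^2=1$ then $M(x)$ is the Fano surface, and if $|x|^2=3$ then $M(x)$ maps birationally onto a theta divisor.

Any two nonzero numerical classes with $\chi(v,w)=0$ can be given phases as in the following hypothesis, after changing the sign of $w$ if necessary.

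\begin{hypothesis}\label{H:pair}
$Y$ is a smooth complex cubic threefold, $v$ and $w$ are classes with $\phi(w)=\phi(v)+\frac13$, and $u=v+w$, with phase between $\phi(v)$ and $\phi(w)$. We fix a theta divisor $\Theta\subset J$, with defining section $\vartheta$. If $|v|=|w|=1$, we require $\Theta\neq a(M(u))$.
\end{hypothesis}

For families $E$ and $F$ we put $\lambda(E,F)=\det\RHom(E,F)^{-1}$. On $\fM(v)\times\fM(w)$ the complex $\RHom(E,F)$ has rank $0$ and Tor-amplitude in $[0,1]$. So $\lambda(E,F)$ has a canonical section $\theta$, which vanishes exactly where $\Hom(E,F)\ne0$. We will see in Lemma \ref{L:seesaw} that there are line bundles $L_v$ on $M(v)$ and $L_w$ on $M(w)$ with
\begin{equation}\label{E:split}
\lambda(E,F)\otimes\big(a(E)+a(F)\big)^*\cO_J(\Theta)\cong L_v\boxtimes L_w .
\end{equation}
Following the construction of \cite{MO} for curves, we set
\[
D(E,F)=\theta(E,F)\cdot\vartheta\big(a(E)+a(F)\big)\ \in\ H^0(M(v),L_v)\otimes H^0(M(w),L_w).
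\]
For the single theta divisor excluded in Hypothesis \ref{H:pair}, the second factor vanishes identically.

\subsection{Statements of main results}

\begin{thm}[Strange duality]\label{T:main}
Under Hypothesis \ref{H:pair}, a general $V\in\fM(u)$ fits into a finite number $N=N(v,w)\geq1$ of exact triangles $E_i\to V\to F_i$ with $E_i\in\fM(v)$ and $F_i\in\fM(w)$, up to isomorphism. The sections $D(-,F_i)$ form a basis of $H^0(M(v),L_v)$, the sections $D(E_i,-)$ form a basis of $H^0(M(w),L_w)$, and $D$ induces an isomorphism
\[
H^0(M(v),L_v)^*\xrightarrow{\ \cong\ }H^0(M(w),L_w).
\]
\end{thm}

\begin{thm}[Vanishing]\label{T:vanishing}
Under Hypothesis \ref{H:pair}, let $i>0$. If $|v|\ge2$ then $H^i(M(w),L_w)=0$, and if $|w|\ge2$ then $H^i(M(v),L_v)=0$.
\end{thm}

For the third statement, choose $E_0\in\fM(v)$ and $F_0\in\fM(w)$, and translate the two Abel--Jacobi maps so that $a(E_0)=a(F_0)=0$. The \emph{Verlinde complexes} are
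\[
\cE=Ra_*\lambda(-,F_0),\qquad \cF=Ra_*\lambda(E_0,-)\qquad\text{in } D^b(J).
\]
Let $\Phi$ be the Fourier--Mukai transform whose kernel is the Poincar\'e bundle $\mathbf P=\cO(p_1^*\Theta+p_2^*\Theta-m^*\Theta)$, where $m:J\times J\to J$ is the addition map.

\begin{thm}\label{T:FM}
Under Hypothesis \ref{H:pair}, suppose that $|v|,|w|\ge2$. Then $\theta$ induces an isomorphism $\cE^\vee\cong\Phi(\cF)$. For general $c\in J$, let $M(v,c)=a^{-1}(c)$, and let $E\in M(v,c)$. Then $\theta$ induces an isomorphism
\[
H^0\big(M(v,c),\lambda(-,F_0)\big)^*\cong H^0\big(M(w),\lambda(E,-)\big),
\]
and both line bundles have no higher cohomology.
\end{thm}

\begin{rem}
We do not obtain a closed formula for $N(v,w)$ in general. Corollary \ref{C:lines} gives one when $M(v)$ is the Fano surface.
\end{rem}

\subsection{Notation}

We work over $\bC$, and use the same letter for a universal family and for its members. For a family $\kappa$ of classes in $K_0(\Ku(Y))$ we write $\cT(\kappa)=a(\kappa)^*\cO_J(\Theta)$, and $\vartheta(\kappa)$ for the pullback of $\vartheta$. Thus the left side of \eqref{E:split} is $\lambda(E,F)\otimes\cT(E+F)$. Stacks are classical except in Section \ref{S:virtual}.

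\section{Harder--Narasimhan strata and Quot spaces}

\subsection{A brief review of the Kuznetsov component}\label{S:review}

The Serre functor $S$ of $\Ku(Y)$ satisfies $S^3\cong[5]$ \cite{Ku}. The numerical Grothendieck group, with the quadratic form $|x|^2$, is the hexagonal lattice $\bZ[\zeta]$, where $\zeta=e^{\pi i/3}$ \cite{BMMS}. There is a Serre-invariant stability condition, unique up to the action of $\widetilde{\mathrm{GL}}{}_2^+(\mathbb R)$ \cite{PY,FP}. We choose it so that the central charge is an isometry, and denote its slicing by $\cP$. Then $S$ acts by a rotation, so $S\cP(\phi)=\cP(\phi+\frac53)$. Serre duality gives, for $A\in\cP(\alpha)$ and $B\in\cP(\beta)$,
\begin{equation}\label{E:range}
\Ext^i(A,B)=0\quad\text{unless}\quad 0\le\beta+i-\alpha\le\tfrac53 .
\end{equation}
In particular $\Ext^{\geq2}(A,B)=0$ if $\alpha-\beta<\frac13$. Serre duality also gives $\chi(x,\zeta^{-1}x)=\chi(x,x)$, which determines the Euler form:
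\begin{equation}\label{E:euler}
\chi(x,y)=-\tfrac{2}{\sqrt3}\,|x|\,|y|\,\sin\pi\big(\tfrac13+\phi(x)-\phi(y)\big).
\end{equation}
Under Hypothesis \ref{H:pair} we have $\chi(v,w)=0$ and $\chi(w,v)=-|v||w|$.

By \eqref{E:range}, $\fM(x)$ is smooth of dimension $|x|^2$. It is of finite type, and $M(x)$ is a proper algebraic space \cite{BLM,LLPZ}. Since $M(x)$ is \'etale locally a reductive quotient of a smooth affine variety, it is normal with rational singularities.

To define $a$, choose a splitting $s$ of the surjection from $K_0(\Ku(Y))$ to the numerical Grothendieck group. Let $a(\kappa)\in J$ be the Abel--Jacobi invariant of the homologically trivial cycle $c_2(\kappa-s[\kappa])$. This is a homomorphism $K_0(\Ku(Y))\to J$. It is algebraic in smooth families, and so it induces morphisms $M(x)\to J$. We will use the following results.

\begin{enumerate}[label=(F\arabic*)]
\item\label{F:irr} Every $M(x)$ is nonempty and irreducible. If $x$ is primitive and $|x|^2>4$, then $a$ is surjective with connected fibers \cite[\S1]{LLPZ}.
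\item\label{F:small} If $|x|^2=1$, then $M(x)$ is the Fano surface and $a$ is its Albanese embedding \cite{BMMS,PY,CG}. If $|x|^2=3$, then $a$ is birational onto a theta divisor, which is normal \cite{BBF}. If $|x|^2=4$, then $a$ is the blowup of $J$ along a smooth surface \cite{Dr,Qin}. For each of these norms, the classes form one orbit under $S$ and shifts.
\item\label{F:nef} The Bayer--Macr\`i class has positive degree on every curve in $M(x)$ \cite[Thm.~21.25]{BLM}.
\item\label{F:proj} $M(x)$ is projective. See \cite{LLPZ} for primitive $x$, and \cite[Thms.~1.7, 1.8]{ALT} in general.
\end{enumerate}
The last two are used only for higher cohomology. It follows from \ref{F:irr} that the smooth stack $\fM(x)$ is irreducible.

\subsection{Dimensions of strata}

The hearts of $\Ku(Y)$ are not hereditary. However, \eqref{E:range} lets us count parameters whenever the phases involved lie in a short interval.

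\begin{lem}\label{L:dimension}
\begin{enumerate}[label=(\arabic*)]
\item Let $\mathfrak A$ and $\mathfrak B$ be finite type stacks of objects of classes $x$ and $y$ in one heart $\cP(t,t+1]$, with $\dim\mathfrak A\le|x|^2$ and $\dim\mathfrak B\le|y|^2$. Suppose that $\Ext^{\ge2}(B,A)=0$ for all $A\in\mathfrak A$ and $B\in\mathfrak B$. Then the objects $V$ that fit into an exact sequence $0\to A\to V\to B\to0$ form a locus of dimension at most $|x+y|^2+\chi(x,y)$ in the stack of objects.
\item Let $I$ be a closed interval of length at most $\frac23$. The objects of class $z$ in $\cP(I)$ form a locus of dimension at most $|z|^2$. If the length is less than $\frac23$, the unstable ones form a locus of dimension less than $|z|^2$.
\end{enumerate}
\end{lem}

\begin{proof}
The stack of exact sequences has fiber $\Ext^1(B,A)/\Hom(B,A)$ over $(A,B)$. Its dimension is therefore at most
\[
|x|^2+|y|^2-\chi(y,x)=|x+y|^2+\chi(x,y).
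\]
It is representable over the stack of objects $V$, which proves (1).

In (2) there are finitely many Harder--Narasimhan types, and we use induction on their length. Let $A$ be the first Harder--Narasimhan factor of an unstable object, let $B$ be the quotient, and let $x,y$ be their classes. By \eqref{E:range} and induction, (1) applies. The difference $\phi(x)-\phi(y)$ is positive and at most the length of $I$. So \eqref{E:euler} gives $\chi(x,y)\le0$, with strict inequality if that length is less than $\frac23$.
\end{proof}

Applying (1) to classes of equal phase shows that stable objects are dense in $\fM(x)$.

From now on we assume Hypothesis \ref{H:pair}. We rotate the stability condition so that
\[
\phi(v)=0,\qquad \phi(u)=\psi\in(0,\tfrac13),\qquad\phi(w)=\tfrac13 .
\]
Part (1) of the next proposition is an analogue of Hirschowitz's lemma on tensor products of general bundles on a curve. The dominance in part (2) was proved in \cite{LLPZ} when $v$ and $w$ are multiples of classes of norm one.

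\begin{prop}\label{P:generic}
\begin{enumerate}[label=(\arabic*)]
\item There is a dense open substack of $\fM(v)\times\fM(w)$ on which $\RHom(E,F)=0$ and $\Ext^2(F,E)=0$.
\item Let $\mathfrak E$ be the vector bundle over this substack with fiber $\Ext^1(F,E)$. For a general point $E\to V\to F$ of $\mathfrak E$ the object $V$ is semistable, and the rational map $\mathfrak E\dashrightarrow\fM(u)$ is dominant.
\end{enumerate}
\end{prop}

\begin{proof}
Both conditions in (1) are open, and they are inherited by $(E^{\oplus k},F^{\oplus l})$. So we may assume that $v$ and $w$ are primitive. Then $w=\zeta v$, and all semistable objects of these classes are stable. Put $n=|v|^2=|w|^2=|w-v|^2$.

The group $\Ext^2(F,E)$ is dual to $\Hom(E,SF[-2])$, a space of maps between stable objects of phase $0$. It vanishes for general $(E,F)$, because $\dim M(v)>0$. For such pairs $\dim\Ext^1(F,E)=-\chi(w,v)=n$.

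Let $h$ be the generic value of $\dim\Hom(E,F)$. Over a dense open substack of $\fM(v)\times\fM(w)$, the triples $(E,F,f:E\to F)$ form a vector bundle of total dimension $2n+h$. The cone $W$ of $f$ has class $w-v$ and lies in $\cP[\frac13,1]$. By Lemma \ref{L:dimension}(2), it varies in a locus of dimension at most $n$. The triple is recovered from the exact sequence
\[
0\to F\to W\to E[1]\to0
\]
in $\cP(0,1]$. Hence the triples with a given cone $W$ form a space of subobjects of $W$. Its tangent spaces are the groups $\Hom(F,E[1])$, which have dimension $n$. It follows that $2n+h\le2n$, so $h=0$. Since $\RHom(E,F)$ lies in degrees $0$ and $1$ and has Euler characteristic zero, (1) follows.

Now let $v,w$ be arbitrary again. The stack $\mathfrak E$ is irreducible of dimension $|v|^2+|w|^2+|v||w|=|u|^2$. Its map to the stack of objects $V$ is representable. It is quasi-finite, because the tangent spaces of its fibers are $\Hom(E,F)=0$. Every $V$ in its image lies in $\cP[0,\frac13]$, so the general one is semistable by Lemma \ref{L:dimension}(2). Dominance follows because $\fM(u)$ is irreducible of dimension $|u|^2$.
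\end{proof}

\subsection{Quot spaces}

Let $\cA=\cP(-\frac23,\frac13]$. The class $w$ has the largest possible phase in this heart. So every quotient in $\cA$ of an object of $\cP(\frac13)$ lies in $\cP(\frac13)$. Quot spaces in hearts are constructed in general in \cite[\S11]{BLM}. We include a direct argument for the case we need.

\begin{lem}\label{L:quot}
Let $V$ be a family of objects of $\cA$ over a finite type scheme $B$. The stack of triples $(b,F,p)$, with $F\in\fM(w)$ and $p:V_b\to F$ an epimorphism in $\cA$, is an algebraic space projective over $B\times M(w)$.
\end{lem}

\begin{proof}
Choose a semistable object $G$ with phase in $(-\frac23,-\frac13)$. By \eqref{E:range} and \eqref{E:euler}, for each nonzero $F\in\cP(\frac13)$ the complex $\RHom(G,F)$ is a nonzero vector space in degree $0$. Thus $\Hom(G,-)$ is exact and faithful on $\cP(\frac13)$. The frame bundle $U$ of the vector bundle $\Hom(G,F)$ on $\fM(w)$ is therefore an algebraic space. It is cohomologically affine over $M(w)$, hence affine over $M(w)$, and $\fM(w)=[U/\mathrm{GL}_r]$.

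The stack of all triples $(b,F,p:V_b\to F)$ is a cone over $B\times\fM(w)$. Scalar automorphisms of $F$ scale this cone, so its good moduli space is $B\times M(w)$. We apply the Hilbert--Mumford criterion to the line bundle $\det\Hom(G,F)$, which comes from a character of $\mathrm{GL}_r$.

A one-parameter subgroup with a limit corresponds to a $\bZ$-filtration $F_{\ge j}$ of $F$ in $\cP(\frac13)$ such that $p$ factors through $F_{\ge0}$; see \cite[\S7]{AHH}. With the appropriate sign convention its weight is $\sum_j j\,\chi(G,\mathrm{gr}_jF)$. If $p$ is an epimorphism, then $F_{\ge0}=F$, and the weight is positive for every nontrivial filtration. Otherwise, placing the cokernel of $p$ in degree $-1$ gives a negative weight. So the epimorphisms form both the stable and the semistable locus. They have no nontrivial automorphisms, and the lemma follows from geometric invariant theory.
\end{proof}

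\begin{cor}\label{C:cover}
For every class $x$ there is a smooth connected projective variety $T_x$ with a dominant morphism $T_x\to\fM(x)$, such that $T_x\to M(x)$ has connected fibers.
\end{cor}

\begin{proof}
After rotating we may take $x=w$. Apply Lemma \ref{L:quot} to the single object $V=G$. The resulting proper space is open in a vector bundle over $\fM(w)$, so it is smooth and irreducible. Its fiber over a stable point $F$ is the projective space of $\Hom(G,F)$. Take $T_x$ to be a smooth projective modification of it. The fibers are connected because $M(x)$ is normal.
\end{proof}

Let $\pi:Q\to\fM(u)$ be the stack of epimorphisms $V\to F$ with $V\in\fM(u)$ and $F\in\fM(w)$. By Lemma \ref{L:quot}, $\pi$ is representable and proper. The kernel $E$ of $V\to F$ has class $v$, but it need not be semistable, so $L_v$ does not pull back to all of $Q$. The next estimate says that this happens only in codimension two.

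\begin{prop}\label{P:codim}
There is an open substack $\fM^\circ\subset\fM(u)$, with complement of codimension at least two, such that $E$ is semistable at every point of $Q^\circ=\pi^{-1}(\fM^\circ)$. The stack $Q^\circ$ is smooth of dimension $|u|^2$, and the Jacobian determinant of $\pi$ generates the same ideal on $Q^\circ$ as $\theta(E,F)$.
\end{prop}

\begin{proof}
Suppose that $E$ is unstable. Let $A\subset E$ be its first Harder--Narasimhan factor, and write its class as $x=\alpha v+\beta w$ with $\alpha,\beta\in\mathbb Q$. Since $A\subset V$, we have $0<\phi(x)\le\psi$, that is, $0<\beta\le\alpha$. The object $E/A$ is nonzero and lies in $\cP(-\frac23,\frac13)$, so the coefficient of $v$ in its class is positive. Hence
\[
0<\beta\le\alpha<1 .
\]
The quotient $V/A$ lies in $\cP[\psi,\frac13]$, so $\Ext^{\ge2}(V/A,A)=0$. By Lemma \ref{L:dimension}, the objects $V$ arising in this way have codimension at least
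\begin{equation}\label{E:codim}
-\chi(x,u-x)=\alpha(1-\alpha)|v|^2+\beta(1-\beta)|w|^2+\beta(1-\alpha)|v||w| .
\end{equation}
Now $\alpha|v|^2=-\chi(v,x)$ is an integer strictly between $0$ and $|v|^2$. So $|v|^2\geq2$, and the first term of \eqref{E:codim} is at least $1-|v|^{-2}\ge\frac12$. The second term is at least $\frac12$ for the same reason, as $\beta|w|^2=-\chi(x,w)$. The third term is positive. The integer \eqref{E:codim} is therefore at least $2$. Only finitely many $x$ occur, which proves the first claim.

Locally on $\fM(u)\times\fM(w)$, write $\RHom(V,F)=[H_0\xrightarrow{d}H_1]$ with $H_0,H_1$ locally free. Then $Q$ is open in the locus $\{d(p)=0\}$ in the total space of $H_0$. The cokernel of the differential of this equation is a quotient of
\[
\operatorname{coker}\big(\Ext^1(V,V)\to\Ext^1(V,F)\big)\subset\Ext^2(V,E).
\]
On $Q^\circ$ this group vanishes by \eqref{E:range}, since $\psi<\frac13$. So $Q^\circ$ is smooth of dimension $|u|^2+|w|^2+\chi(u,w)=|u|^2$. The relative tangent complex of $\pi$ there is the cone of $\RHom(F,F)\to\RHom(V,F)$, which is $\RHom(E,F)$. Hence the Jacobian determinant and $\theta(E,F)$ both generate the zeroth Fitting ideal of $\Omega_\pi$.
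\end{proof}

The description of a determinantal divisor as a ramification divisor also appears, for Schubert varieties, in \cite{BKR}.

\section{Line bundles and the Abel--Jacobi map}

\subsection{The see-saw lemma}

Let $E$ be a family of objects of $\Ku(Y)$ over a smooth projective variety $T$. The only odd cohomology of $Y$ is $H^3$. So the only K\"unneth component of $\ch(E)$ involving $H^1(T)$ is a class $\xi_E\in H^1(T)\otimes H^3(Y)$, which is a component of $\ch_2(E)$. Up to a universal sign, it is the pullback under $a(E)$ of the class $\xi\in H^1(J)\otimes H^3(Y)$ given by the identification $H_1(J,\bZ)=H^3(Y,\bZ)$. The principal polarization is induced by the intersection form, and
\begin{equation}\label{E:xi}
\int_Y\xi^2=2[\Theta].
\end{equation}
To check the sign, write $\xi=\sum_j(\bar\alpha_j\otimes\omega_j+\alpha_j\otimes\bar\omega_j)$ with $\alpha_j\in H^{1,0}(J)$ and $\omega_j\in H^{2,1}(Y)$. By the Hodge--Riemann relations we may take $\int_Y\omega_j\bar\omega_k=i\delta_{jk}$. Then $\int_Y\xi^2=2i\sum_j\alpha_j\bar\alpha_j$, which is positive.

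\begin{lem}\label{L:seesaw}
Let $B$ be a finite product of stacks $\fM(x)$. Let $E$ be a family over $B$ of objects of $\Ku(Y)$ of numerical class $v$, not necessarily semistable. Then the line bundle $\lambda(E,F)\otimes\cT(E+F)$ on $B\times\fM(w)$ is the exterior product of a line bundle on $B$ and a line bundle on $M(w)$. In particular, \eqref{E:split} holds.
\end{lem}

\begin{proof}
The automorphism group $\prod_i\mathrm{GL}_{m_i}$ of a polystable object $F=\bigoplus F_i^{\oplus m_i}$ acts on $\lambda(E,F)$ through $\prod_i\det^{-\chi(v,F_i)}=1$. So the line bundle descends to $B\times M(w)$ \cite[Thm.~10.3]{Al}. By the see-saw theorem, it suffices to show that the induced map $B\to\Pic M(w)$ is constant.

By Corollary \ref{C:cover}, $B$ is dominated by a smooth connected projective variety $T$, and $\Pic M(w)\to\Pic T_w$ is injective. It is therefore enough to show that the first Chern class of our line bundle on $T\times T_w$ has no component in $H^1(T)\otimes H^1(T_w)$. By Grothendieck--Riemann--Roch, this component of $c_1(\lambda(E,F))$ is $-\int_Y\xi_E\xi_F$, since dualizing does not change $\ch_2$. By \eqref{E:xi}, we have $c_1(\cT(E+F))=\frac12\int_Y(\xi_E+\xi_F)^2$, whose mixed component is $+\int_Y\xi_E\xi_F$. The two cancel.

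For $B=\fM(v)$, the factor on $B$ descends to $M(v)$ by the same computation of characters.
\end{proof}

\begin{lem}\label{L:canonical}
Let $E$ be a family of objects of class $x$ over a smooth projective curve, and let $E^-$ be a fixed object of class $\zeta^{-1}x$. Then
\[
\deg\lambda(E,E)=\deg\lambda(E^-,E)-2\deg\cT(E).
\]
\end{lem}

\begin{proof}
Let $E_1$ be one member of the family. Grothendieck--Riemann--Roch and \eqref{E:xi} give
\[
\deg\lambda(E,E)=\deg\lambda(E_1,E)+\deg\lambda(E,E_1)-2\deg\cT(E).
\]
By Serre duality $\lambda(E,E_1)\cong\lambda(S^{-1}E_1,E)^{-1}$. The numerical class of $[E_1]-[S^{-1}E_1]$ is $(1-\zeta)x=\zeta^{-1}x$.
\end{proof}

\subsection{Cohomology of the Abel--Jacobi fibration}

For primitive classes the following is a consequence of the theorem of \cite{LLPZ} that the general fiber of $a$ is Fano.

\begin{prop}\label{P:AJ}
If $|x|\ge2$, then $a:M(x)\to J$ is surjective with connected fibers, and $Ra_*\cO_{M(x)}=\cO_J$.
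\end{prop}

\begin{proof}
Write $x=kx_0$ with $x_0$ primitive. For $x=x'+x''$, with $x'$ and $x''$ positive multiples of $x_0$, consider the direct sum map $M(x')\times M(x'')\to M(x)$. Suppose that its composition with $a$ is surjective with connected fibers. Then the product surjects onto the Stein factorization of $a$, which is irreducible, so $a$ is also surjective with connected fibers. The supposition holds as soon as the first claim is known for $x'$.

By \ref{F:irr} and \ref{F:small}, this leaves only the case $x=2x_0$ with $|x_0|^2=3$. There $M(x_0)$ maps with connected fibers onto a theta divisor $\Theta'$. The fibers $\Theta'\cap(c-\Theta')$ of the sum map $\Theta'\times\Theta'\to J$ are nonempty and connected, because $\Theta'$ is ample. This proves the first claim.

For the second claim we may assume $|x|>2$, by \ref{F:small}. The strictly semistable locus of $M(x)$ is the union of the images of the direct sum maps. These have codimension at least $2|x'||x''|-1\ge3$. The line bundle $\lambda(E,E)$ descends to $M(x)$, because the Euler form is symmetric on multiples of $x_0$. On the stable locus it is the anticanonical bundle. Hence $M(x)$ has Gorenstein rational singularities, with $-K_{M(x)}=\lambda(E,E)$.

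Let $E$ be a family in $\fM(x)$ over a projective curve $C$, and let $E^-$ be as in Lemma \ref{L:canonical}. The degree of $\lambda(E^-,E)$ and the degree of the Bayer--Macr\`i class are both obtained by applying a nonzero linear functional vanishing on $x$ to the class of $R\Gamma(C,E)$. The numerical Grothendieck group has rank two, so the two divisor classes are nonzero multiples of each other. The factor is positive, since $\lambda(E^-,-)$ has a nonzero section for a suitable $E^-$ by Proposition \ref{P:generic}(1).

By \ref{F:nef}, \ref{F:proj} and Lemma \ref{L:canonical}, a general fiber of $a$ is thus a projective klt variety whose anticanonical divisor has positive degree on every curve. Such a variety is rationally connected \cite{LOWYZ}, so its structure sheaf has no higher cohomology. For a fibration between projective varieties with rational singularities, this vanishing on the general fiber implies that $R^ia_*\cO=0$ for $i>0$ \cite[Thm.~7.1]{Ko}.
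\end{proof}

\begin{cor}\label{C:liouville}
$H^0(\fM(u),\cT(V))$ is one-dimensional, spanned by $\vartheta(V)$. If $|u|\ge2$, the higher cohomology of $\cT(V)$ vanishes.
\end{cor}

\begin{proof}
For $|u|\ge2$ this follows from Proposition \ref{P:AJ}. Otherwise $|v|=|w|=1$ and $|u|^2=3$. Then $a_*\cO=\cO_{\Theta'}$ for a theta divisor $\Theta'\ne\Theta$, by \ref{F:small}. The nontrivial line bundle $\cO_J(\Theta-\Theta')\in\Pic^0(J)$ has no cohomology, so $H^0(J,\cO(\Theta))\to H^0(\Theta',\cO(\Theta))$ is an isomorphism.
\end{proof}

\section{The strange duality theorem}

\subsection{The interpolation formula}

By Proposition \ref{P:codim} and generic smoothness, there is a dense open substack $\mathfrak U\subset\fM^\circ$ over which $\pi$ is finite \'etale and $\vartheta(V)\ne0$. Let $N$ be the degree of $\pi$ over $\mathfrak U$. For $V\in\mathfrak U$ we write
\[
0\to E_i\to V\to F_i\to0,\qquad i=1,\ldots,N,
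\]
for the points of $\pi^{-1}(V)$. These are exactly the triangles in Theorem \ref{T:main}. By Proposition \ref{P:generic}(2) we have $N\ge1$, and as $V$ varies in $\mathfrak U$ the pairs $(E_i,F_i)$ sweep out a dense subset of $M(v)\times M(w)$.

Since $\pi$ is \'etale over $\mathfrak U$, we have $\theta(E_i,F_i)\ne0$. For $i\ne j$ the composition $E_i\to V\to F_j$ is nonzero. Otherwise $E_i\subset E_j$, and these subobjects would be equal because they have the same class. This gives the familiar orthogonality of \cite{Bel,MO,DSW}:
\begin{equation}\label{E:diagonal}
D(E_i,F_j)\ne0\iff i=j .
\end{equation}

\begin{prop}\label{P:interpolation}
For $s\in H^0(M(v),L_v)$ and $t\in H^0(M(w),L_w)$, the number
\begin{equation}\label{E:pairing}
\langle s,t\rangle=\sum_{i=1}^N\frac{s(E_i)\,t(F_i)}{D(E_i,F_i)}
\end{equation}
does not depend on $V\in\mathfrak U$.
\end{prop}

\begin{proof}
On $Q^\circ$ we have $a(E)+a(F)=a(V)$. By \eqref{E:split}, $s(E)t(F)$ is a regular section of $\lambda(E,F)\otimes\pi^*\cT(V)$ on $Q^\circ$. Hence
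\[
\tau(V)=\sum_{i=1}^N\frac{s(E_i)\,t(F_i)}{\theta(E_i,F_i)}
\]
is a section of $\cT(V)$ over $\mathfrak U$. We claim that it extends to $\fM(u)$.

The stack $\fM(u)$ is smooth, so it suffices to show that $\tau$ has no pole at a codimension one point of a smooth chart. By Proposition \ref{P:codim}, such a point lies over $\fM^\circ$. Let $R$ be its local ring. The components of $Q^\circ$ that dominate $\operatorname{Spec}R$ are regular, proper and generically finite over it. They are flat over $R$, hence finite. Let $R'$ be the product of their coordinate rings. By Proposition \ref{P:codim}, the different of $R'/R$ is generated by $\theta$. So, after trivializing $\cT(V)$, the element $st/\theta$ lies in the inverse different. Its trace, which is $\tau$, therefore lies in $R$. This proves the claim.

By Corollary \ref{C:liouville}, $\tau$ is a constant multiple of $\vartheta(V)$. The constant is the sum \eqref{E:pairing}.
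\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Fix $V\in\mathfrak U$, and consider the evaluation map
\[
H^0(M(w),L_w)\to\bigoplus_{j=1}^NL_w|_{F_j}.
\]
By \eqref{E:diagonal}, it sends the sections $D(E_i,-)$ to a basis of the target.

Suppose that $t$ lies in its kernel. Computing \eqref{E:pairing} with $V$ shows that $\langle s,t\rangle=0$ for every $s$. Now take any $V'\in\mathfrak U$, with quotients $F'_1,\ldots,F'_N$. Computing \eqref{E:pairing} with $V'$ and using \eqref{E:diagonal}, we find
\[
t(F'_j)=\langle D(-,F'_j),t\rangle=0 .
\]
The points $F'_j$ are dense in the reduced space $M(w)$, so $t=0$. Thus evaluation is an isomorphism, and the $D(E_i,-)$ form a basis.

Formula \eqref{E:pairing} is symmetric in its two arguments. The same reasoning therefore shows that the $D(-,F_i)$ form a basis of $H^0(M(v),L_v)$, and that the evaluations at the points $E_i$ form a basis of its dual. The duality map sends evaluation at $E_i$ to $D(E_i,-)$, so it is an isomorphism.
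\end{proof}

\subsection{A virtual interpolation formula}\label{S:virtual}

Higher cohomology is sensitive to loci of codimension two, so we must now integrate over all of $Q$. We do this with its quasi-smooth derived structure. We use Grothendieck duality for derived stacks as in \cite{GR}. In particular, for a projective quasi-smooth morphism, the dualizing complex and the trace map commute with derived base change.

By \ref{F:proj} and the proof of Lemma \ref{L:quot}, each $\fM(x)$ is the quotient of a smooth quasi-projective variety by a linearized action of some $\mathrm{GL}_r$. So on a product of these stacks, a perfect complex $\cH$ of Tor-amplitude in $[0,1]$ is a two-term complex $[H_0\to H_1]$ of vector bundles. Its derived total space $\bV(\cH)=\operatorname{Spec}\operatorname{Sym}(\cH^\vee)$ is the derived zero locus of a section of $H_1$ on the total space of $H_0$. The relative dualizing complex of $\bV(\cH)$ is therefore the pullback of
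\begin{equation}\label{E:omega}
\det(\cH)^{-1}[\rank\cH].
\end{equation}
This is a case of the formula for quasi-smooth quotient stacks in \cite[Lem.~3.7]{HL}. It remains true after derived base change. It also holds equivariantly for the scaling action of $\mathbb G_m$, after twisting by a character that depends only on $\rank\cH$.

Let $\cQ$ be the open substack of $\bV(\RHom(V,F))$, over $\fM(u)\times\fM(w)$, that parameterizes epimorphisms. Its classical truncation is $Q$. We write $q:\cQ\to\fM(u)\times\fM(w)$ for the structure map, and again $\pi:\cQ\to\fM(u)$ for the projection, which is projective and quasi-smooth. The dualizing complex of $\fM(w)$ is $\lambda(F,F)^{-1}[\,|w|^2\,]$, and $\chi(u,w)=-|w|^2$. So \eqref{E:omega} gives
\[
\omega_\pi\cong\lambda(V,F)\otimes\lambda(F,F)^{-1}.
\]
On $\cQ\times\fM(w)$ let $F'$ be the universal object of the second factor, and set
\[
\Lambda=\lambda(V,F')\otimes\lambda(F,F')^{-1}.
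\]
The derived fiber product $\cQ^{(2)}=\cQ\times_{\fM(u)}\cQ$ parameterizes pairs of epimorphisms $V\to F$ and $V\to F'$. It maps to $\cQ\times\fM(w)$ by forgetting the second epimorphism. Let $\Delta:\cQ\to\cQ^{(2)}$ be the diagonal. The next lemma is the virtual form of \eqref{E:diagonal}.

\begin{lem}\label{L:gysin}
There is a section $\tilde\theta$ of $\Lambda$ on $\cQ\times\fM(w)$ whose pullback to $\cQ^{(2)}$ factors as
\[
\cO\to\Delta_*\cO_\cQ\xrightarrow{\ \gamma\ }\Lambda,
\]
where the first map is restriction and the adjoint $\cO_\cQ\to\Delta^!\Lambda$ of $\gamma$ is an isomorphism.
\end{lem}

\begin{proof}
Over $\cQ\times\fM(w)$, composition with $V\to F$ defines a $\mathbb G_m$-equivariant morphism
\[
j:\bV_1=\bV(\RHom(F,F'))\to\bV_2=\bV(\RHom(V,F')).
\]
It is a closed immersion, because $\Hom(F,F')\to\Hom(V,F')$ is injective at every point. The two complexes have the same rank $\chi(w,w)=\chi(u,w)$. So \eqref{E:omega} gives an equivariant isomorphism $\cO_{\bV_1}\cong j^!\Lambda$, where $\Lambda$ is pulled back from the base and has weight zero. We obtain an invariant section
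\[
\cO_{\bV_2}\to j_*\cO_{\bV_1}\to\Lambda .
\]
The weight zero part of $\operatorname{Sym}(\RHom(V,F')^\vee)\otimes\Lambda$ is $\Lambda$. Hence this section is the pullback of a section $\tilde\theta$ on $\cQ\times\fM(w)$.

Now $\cQ^{(2)}$ is the open substack of $\bV_2$ on which $V\to F'$ is an epimorphism. Its preimage in $\bV_1$ is the locus where $F\to F'$ is an epimorphism, or equivalently an isomorphism. Since $\Ext^{\ge2}(F,F)=0$, the stack $\fM(w)$ equals its derived enhancement. So this preimage is $\cQ$, and $j$ restricts to $\Delta$.
\end{proof}

\subsubsection*{Completing the proof of Theorem \ref{T:vanishing}}

\begin{proof}
Assume that $|v|\ge2$, and let $t\in H^i(M(w),L_w)$ with $i>0$. Put $\cL=\cT(V)\boxtimes L_w$ on $\fM(u)\times\fM(w)$. We will define a class $I(t)\in H^i(\cL)$, show that it is zero, and show that it determines $t$.

Apply Lemma \ref{L:seesaw} to the family $V\oplus F[1]$ over $\fM(u)\times\fM(w)$, with $F'$ in the role of $F$. The resulting line bundle on $M(w)$ is $L_w$, since at a point in the image of $Q^\circ$ the class $[V]-[F]$ is that of a semistable object. Hence
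\[
\Lambda\otimes\cT(V-F+F')\otimes L_w(F')^{-1}
\]
is pulled back from the first two factors of $\fM(u)\times\fM(w)\times\fM(w)$. We can compute it by setting $F'=F$. On $\cQ\times\fM(w)$ the result reads
\begin{equation}\label{E:kernel}
P\otimes\Lambda\cong(\pi\times\mathrm{id})^!\cL,\qquad\text{where } P=L_w(F)\otimes\cT(V-F+F').
\end{equation}
Let $\eta=t(F)\cdot\vartheta(V-F+F')\in H^i(P)$. We define $I(t)$ to be the trace of $\eta\cdot\tilde\theta$ along $\pi\times\mathrm{id}$.

By Corollary \ref{C:liouville} and the K\"unneth formula, $I(t)=\vartheta(V)\boxtimes t'$ for some $t'\in H^i(M(w),L_w)$. Restrict to $\{V\}\times\fM(w)$ for one $V\in\mathfrak U$. The fiber $\pi^{-1}(V)$ is finite, so the positive degree class $t(F)$ vanishes on it. By base change the restriction of $I(t)$ is zero. Since $\vartheta(V)\ne0$, we get $t'=0$, and so $I(t)=0$.

Next we pull back along $q$. The base change of $\pi\times\mathrm{id}$ along $q$ is the second projection $p_2:\cQ^{(2)}\to\cQ$. So $q^*I(t)$ is the trace of $\eta\cdot\tilde\theta$ along $p_2$. By Lemma \ref{L:gysin} and \eqref{E:kernel}, this trace is the image of $\Delta^*\eta$ under the isomorphism
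\[
\Delta^*P\cong\Delta^!(P\otimes\Lambda)\cong\Delta^!p_2^!q^*\cL\cong q^*\cL .
\]
Since $\Delta^*\eta=q^*(\vartheta(V)\boxtimes t)$, we conclude that
\begin{equation}\label{E:killed}
q^*(\vartheta(V)\boxtimes t)=0 .
\end{equation}

The map $a:M(v)\to J$ is surjective, because $|v|\ge2$. By Proposition \ref{P:generic}(2), it follows that the proper space $Q\times_{\fM(u)}T_u$ surjects onto $J\times M(w)$ under $(V\to F)\mapsto(a(V),F)$. Let $Z$ be a smooth projective model of an irreducible component that surjects, and let $h:Z\to J\times M(w)$ be the induced map. The target has rational singularities, so $\cO\to Rh_*\cO_Z$ splits \cite[Thm.~2.12]{Bh}. Thus $h^*$ is injective on the cohomology of any line bundle. By \eqref{E:killed} we have $h^*(\vartheta\boxtimes t)=0$, and therefore $t=0$.

For the other half of the theorem, let $E'=SE[-1]$. This identifies $M(v)$ with $M(v')$ for a class $v'$ of phase $\frac23$, and the pair $(w,v')$ again has phase difference $\frac13$. Serre duality gives $\lambda(F,E')\cong\lambda(E,F)$. On numerically trivial classes in $K_0$, the functor $S[-1]$ acts by tensoring with $\cO_Y(-2)$, which does not change their second Chern class. So $a(E')-a(E)$ is constant. Hence $L_v$ is the line bundle $L_{v'}$ attached to the pair $(w,v')$ and a translate of $\Theta$, and the first half applies when $|w|\ge2$.
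\end{proof}

\section{Applications}

\subsection{Fixed Abel--Jacobi invariant}

We deduce Theorem \ref{T:FM} by letting $\Theta$ range over all theta divisors.

\begin{proof}[Proof of Theorem \ref{T:FM}]
With the normalization $a(E_0)=a(F_0)=0$, restricting \eqref{E:split} gives
\[
L_v=\lambda(-,F_0)\otimes a^*\cO(\Theta),\qquad L_w=\lambda(E_0,-)\otimes a^*\cO(\Theta).
\]
Hence $\lambda(E,F)\cong\big(\lambda(-,F_0)\boxtimes\lambda(E_0,-)\big)\otimes(a\times a)^*\mathbf P$. So $\theta$ is an element of
\[
H^0\big(J\times J,(\cE\boxtimes\cF)\otimes\mathbf P\big)=\Hom(\cE^\vee,\Phi(\cF)).
\]
Call this morphism $\delta$. Up to a scalar it does not depend on the translate $\Theta$.

We apply $R\Gamma(J,(-)\otimes\cO(-\Theta))$ to $\delta$. By Serre duality on the abelian fivefold $J$ and Theorem \ref{T:vanishing}, the source becomes $H^0(L_v)^*[-5]$. Using the automorphism $(m,p_2)$ of $J\times J$ and Theorem \ref{T:vanishing} again, the target becomes
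\[
R\Gamma\big(J\times J,\,m^*\cO(-\Theta)\otimes p_2^*\cF(\Theta)\big)\cong H^5(J,\cO(-\Theta))\otimes H^0(L_w)[-5].
\]
Multiplication by $m^*\vartheta$ maps its cohomology isomorphically onto $H^5(J,\cO)\otimes H^0(L_w)$. The composite map $H^0(L_v)^*\to H^0(L_w)$ is contraction with $\theta\cdot m^*\vartheta=D$. It is an isomorphism by Theorem \ref{T:main}.

Let $K$ be the cone of $\delta$. We have shown that $K(-\Theta)\otimes\alpha$ has no cohomology for any $\alpha\in\Pic^0(J)$. So the Fourier--Mukai transform of $K(-\Theta)$ is zero, and $K=0$.

Finally, take the derived fiber of $\delta$ at a point $c$ over which $M(v)$ is flat. For $E\in M(v,c)$ this gives
\[
R\Gamma\big(M(v,c),\lambda(-,F_0)\big)^*\cong R\Gamma\big(M(w),\lambda(E,-)\big).
\]
The left side lies in degrees $\le0$ and the right side in degrees $\ge0$, so both are concentrated in degree zero.
\end{proof}

\subsection{Ulrich bundles and the Fano surface}

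Let $\ell$ be the class of the ideal sheaf of a line, and put $M_k=M(k\ell)$. For $k\ge2$ this space compactifies the moduli space of stable Ulrich bundles of rank $k$ on $Y$ \cite{FP}, and $M_2$ is the moduli space of minimal instanton sheaves \cite{Qin}. The functor $S^{-1}[2]$ identifies $M_k$ with $M(k\zeta\ell)$. Applied to $v=r\ell$ and $w=k\zeta\ell$, our theorems therefore exchange theta functions of level $k$ on $M_r$ with theta functions of level $r$ on $M_k$. This is a rank--level duality for Ulrich bundles. At level one we can compute the dimension.

\begin{cor}\label{C:lines}
Let $v=\ell$ and $w=k\zeta\ell$ with $k\ge2$. Then
\[
\dim H^0(M_k,L_w)=N(v,w)=1+\frac{5k(k+1)}2 .
\]
\end{cor}

\begin{proof}
On the Fano surface $M_1$, let $C$ be the ample class of the curve of lines meeting a given line. By \cite{CG}, we have $C^2=5$, $K\equiv3C$, $a^*\Theta\equiv2C$ and $\chi(\cO)=6$. Lemma \ref{L:canonical} gives $\lambda(E^-,-)\equiv-K+2a^*\Theta\equiv C$.

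For $F_1$ of class $\zeta\ell$, Serre duality gives $\lambda(-,F_1)\cong\lambda(S^{-1}F_1[1],-)$, and $S^{-1}F_1[1]$ has class $-\zeta^2\ell=\zeta^{-1}\ell$. So $\lambda(-,F_1)\equiv C$, and hence $L_v\equiv(k+2)C$. By Kodaira vanishing and Riemann--Roch,
\[
\dim H^0(M_1,L_v)=6+\tfrac52(k+2)(k-1)=1+\tfrac52k(k+1).
\]
The claim now follows from Theorem \ref{T:main}.
\end{proof}

\end{document}
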